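# Maximal heights bound the character degrees of defect groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a $p$-block of a finite group with defect group $D$, and let $e$ be the largest height of an irreducible character in $B$. We prove that every irreducible character of $D$ has degree at most $p^{Ce}$, where $C$ is an absolute constant. For $e\ge1$ it follows that the derived length of $D$ is at most $\log_2e+O(1)$. This proves two conjectures made by Moretó in 2003, for all finite groups and all primes.

## 1. Introduction

Let $B$ be a $p$-block of a finite group $G$ with defect group $D$. The height $h(\chi)$ of $\chi\in\mathrm{Irr}(B)$ is defined by $\chi(1)_p=|G:D|_p\,p^{h(\chi)}$. Let $e(B)$ be the largest height in $B$. For a $p$-group $P$, let $p^{\beta(P)}$ be its largest irreducible character degree.

Brauer's height zero conjecture, now a theorem [KM, Ru, MNST], says that $e(B)=0$ if and only if $\beta(D)=0$. Moretó [Mo1] conjectured two quantitative forms:

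1. the derived length $\mathrm{dl}(D)$ is bounded in terms of $e(B)$, and the bound is logarithmic;
2. $\beta(D)$ is bounded in terms of $e(B)$.

Both are listed as open in his 2026 survey [Mo2, Conjecture 4.5(1),(2)].

**Previous results.** For $p$-solvable groups, Gluck and Wolf obtained the linear bound $\mathrm{dl}(D)\le2e(B)+1$; see [GW, Mo1]. The conjectures are known for general linear and symmetric groups [Mo1, GMS]. The analogous bounds that use all characters of $G$, instead of one block, follow from work of Yang and Qian [YQ].

**Theorem A.** *There is an absolute constant $C$ such that $\beta(D)\le C\,e(B)$ for every prime $p$ and every $p$-block $B$ of a finite group with defect group $D$.*

**Corollary B.** *$D$ has an abelian subgroup of index at most $p^{4Ce(B)}$. If $e(B)\ge1$, then $\mathrm{dl}(D)\le\log_2e(B)+C'$ for an absolute constant $C'$.*

For $G=D$ we have $e(B)=\beta(D)$, so Theorem A is optimal up to $C$. For $p\ge5$ and $k\ge3$ there are groups of order $p^{2^k-2}$ and derived length $k$ [ENS], so the term $\log_2e(B)$ is also optimal. We do not compute the constants. We do not address the third part of [Mo2, Conjecture 4.5], which concerns the number of distinct heights.

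**Method.** Malle and Schaeffer Fry [MS] study the smallest positive height. They produce characters of height one from characters of relative Weyl groups, and from Lusztig series moved by field automorphisms. In Section 3 we use the same two constructions to produce large heights. Sections 4–8 show that these contributions add up in an arbitrary finite group.

### Conventions

Write $v$ for the $p$-adic valuation. The notation $x\ll y$ means $x\le cy$ for an absolute constant $c$, and "bounded" means bounded by an absolute constant. No constant depends on $p$. A *semisimple* finite group is a central product of quasi-simple groups.

Let $p^{a(P)}$ be the least index of an abelian subgroup of a $p$-group $P$. Then $\beta(P)\le a(P)\le4\beta(P)$ [Is, Theorem 12.26]. For $P_0\le P$ we have $\beta(P_0)\le\beta(P)\le\beta(P_0)+v|P:P_0|$. The Chermak–Delgado subgroup of $P$ is characteristic and abelian, contains $Z(P)$, and has index at most $p^{2a(P)}$. A group of order $p^n>1$ has derived length at most $1+\log_2n$. So Corollary B follows from Theorem A.

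An *affine space* under a finite abelian group $W$ is a set on which $W$ acts regularly. In an affine action, an element $x$ fixes $0$ or $|C_W(x)|$ points, and a group of order coprime to $|W|$ has a fixed point.

### Quoted results

We use the classification of finite simple groups and the following results. Others are stated where they are needed.

**(Q1)** The height zero theorem, and its projective form [Sa]: if $Z\le Z(G)$ is a $p$-group, $\lambda\in\mathrm{Irr}(Z)$, and all of $\mathrm{Irr}(B|\lambda)$ has height zero, then $D/Z$ is abelian.

**(Q2)** If $N\trianglelefteq G$, $\theta\in\mathrm{Irr}(N)$, and $p\nmid\chi(1)/\theta(1)$ for all $\chi\in\mathrm{Irr}(G|\theta)$, then $G/N$ has abelian Sylow $p$-subgroups [NT].

**(Q3)** A nonabelian simple group $S$ is 2-generated, and its Schur multiplier has order at most $|S|$. The group $\mathrm{Out}(S)$ has a metacyclic normal subgroup of index at most 24. If $p$ divides $|S|$, then $|\mathrm{Out}(S)|_p<|S|_p$ [LNTT]. Hence $v|\mathrm{Aut}(E)|\le2v|E/Z(E)|$ if $E$ is semisimple and all its simple quotients have order divisible by $p$.

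**(Q4)** If $S$ has Lie rank $n$ and $x\in\mathrm{Aut}(S)$ has prime order, then $O(n)$ $S$-conjugates of $x$ generate a group containing $S$ [GS]. For any nonabelian simple $S$ and $1\ne x\in S$, the group $S$ is generated by $O(\log|S|/\log|x^S|)$ conjugates of $x$ [LiS].

**(Q5)** If $S$ of Lie type has a nontrivial irreducible projective representation of degree $d$ in cross characteristic, then its rank is $\ll\log d$ and $\log|\mathrm{Aut}(S)|\ll\log^2d$ [LaS]. For large $n$, a nontrivial irreducible $A_n$-module is either the nontrivial composition factor of the natural permutation module or has dimension at least $n^2/5$ [Ja].

## 2. Clifford theory

We use [Na, Chapter 9] freely. Let $N\trianglelefteq G$, and let $B$ have defect group $D$. The blocks of $N$ covered by $B$ are conjugate, and each of their characters lies under a character of $B$. One of them, $b$, is $D$-invariant, has defect group $D\cap N$, and has $\mathrm{Br}_D(b)\neq0$, where $\mathrm{Br}$ is the Brauer homomorphism.

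If $G/N$ is a $p$-group, or if $C_G(D\cap N)\le N$, then $B$ is the only block covering $b$. If in addition $b$ is $G$-invariant, then $DN/N$ is a Sylow subgroup of $G/N$. Heights are unchanged on passing to a normal subgroup of $p'$-index, and they add in central products over $p'$-groups.

For $\theta\in\mathrm{Irr}(N)$ put
$$e(G|\theta)=\max\{v(\chi(1)/\theta(1)):\chi\in\mathrm{Irr}(G|\theta)\}.$$
Then $e(G|\theta)=v|G:G_\theta|+e(G_\theta|\theta)$.

Suppose that $\theta$ is invariant. It extends to a character $\tau$ of a central extension $\hat G$ of $G$. Put $G^\dagger=\hat G/N$, a central extension of $G/N$. Then $\mathrm{Irr}(G|\theta)=\{\tau\eta:\eta\in\mathrm{Irr}(G^\dagger|\lambda)\}$ for a linear character $\lambda$ of the kernel of the extension. The kernel can be taken to be a $p'$-group if the associated cohomology class has $p'$-order. This holds if some $\eta$ has $p'$-degree, or if $\theta$ has $p'$-degree and $p'$-determinantal order.

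For a block $B^\dagger$ of $G^\dagger$, the characters $\tau\eta$ with $\eta\in\mathrm{Irr}(B^\dagger|\lambda)$ lie in one block $B$ of $G$. The image $\bar D\le G/N$ of a defect group of $B^\dagger$ lies in $DN/N$ for some defect group $D$ of $B$ [Mu, Ri]. Comparing degrees gives
$$h(\tau\eta)=h(\theta)+h(\eta)+v|DN/N:\bar D|.\tag{2.1}$$

**Lemma 2.1.** *Let $N\trianglelefteq G$, $\theta\in\mathrm{Irr}(N)$ and $\chi\in\mathrm{Irr}(B|\theta)$.*

*(a) We have $h(\chi)\ge h(\theta)$, and a subgroup of index at most $p^{h(\chi)-h(\theta)}$ in $D$ fixes a $G$-conjugate of $\theta$.*

*(b) If all members of $\mathrm{Irr}(B|\theta)$ have height $h(\theta)$, then $DN/N$ is abelian.*

*In particular, $e(B)\ge e(b)$ if $B$ covers $b$, with strict inequality if $DN/N$ is nonabelian.*

*Proof.* Let $\psi\in\mathrm{Irr}(G_\theta|\theta)$ induce $\chi$, and let $B'$ be its block. All of $\mathrm{Irr}(B'|\theta)$ induces into $B$. After conjugation, a defect group $D'$ of $B'$ lies in $D$, and $h(\chi)=h(\psi)+v|D:D'|$. Now (2.1) gives (a).

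In (b) we get $D'=D$ and $\bar D=DN/N$, and all of $\mathrm{Irr}(B^\dagger|\lambda)$ has height zero. Apply (Q1). ∎

**Lemma 2.2.** *If $Q\trianglelefteq G$ is a $p$-group and $G=DC_G(Q)$, then $\beta(D)\le e(B)+\beta(D/Q)$.*

*Proof.* Let $\delta'\in\mathrm{Irr}(D)$ lie over $\theta\in\mathrm{Irr}(Q)$, and take $\chi\in\mathrm{Irr}(B|\theta)$. Over a large enough $p$-adic ring $\mathcal O$, the block idempotent is $\mathrm{Tr}_D^G(u)$ for some $u\in(\mathcal OG)^D$. Hence $\chi(1)=|G:D|\chi(u)$.

Since $u$ commutes with $D$, the number $\chi(u)$ is an $\mathcal O$-linear combination of the degrees of the constituents of $\chi_D$. So some constituent $\delta$ has $\delta(1)\le p^{h(\chi)}$. By hypothesis $\delta$ lies over $\theta$. Thus $\delta'$ is a constituent of $(\delta_Q)^D=\delta\cdot(1_Q)^D$, and so of $\delta\gamma$ for some $\gamma\in\mathrm{Irr}(D/Q)$. ∎

## 3. Quasi-simple groups

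Fix a sufficiently large absolute constant $n_0>32$, and put $n_1=2n_0$. Let $\mu(w)$ be the largest value of $v(\chi(1))$ for $\chi\in\mathrm{Irr}(S_w)$.

**Lemma 3.1.** *(a) We have $v(w!)\ll\mu(w)$ unless $w=p\le3$.*

*(b) Let $S=A_n$ with $n\ge n_0$, or let $S\ne\mathrm{PSL}_2(p^f)$ be of Lie type in characteristic $p$ with $v|S|\ge n_0$. Let $L$ be a quasi-simple cover of $S$ and $\lambda\in\mathrm{Irr}(Z(L))$. Then $v|S|\ll v(\chi(1))$ for some $\chi\in\mathrm{Irr}(L|\lambda)$. In the Lie case $\chi$ can be chosen different from the Steinberg character.*

*Proof.* In a block of weight $w$ of $S_n$, all degrees have valuation at least $v(n!)-v((pw)!)$. The same holds for spin blocks when $p$ is odd. There are $p$-cores of every size for $p\ge5$ [GO], and $\bar p$-cores of every size for $p\ge11$ [Ki].

For the remaining primes we can arrange $w=O(\sqrt n)$. Use the 2-cores $(k,k-1,\dots)$, the 3-cores $(k,k-2,\dots)$ and the $\bar p$-cores $(1+kp,\dots,1+p,1)$. For faithful characters with $p=2$, use a basic spin character. This proves (b) for $A_n$. It also proves (a) apart from finitely many cases, which follow from the Itô–Michler theorem.

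In the Lie case we may take $L=\mathbf G^F$ with $\mathbf G$ simply connected. For $\lambda=1$ use the unipotent degrees [Ca, §§13.8–13.9]. In bounded rank, any unipotent character other than the trivial and Steinberg characters works. In large rank, the Alvis–Curtis dual of a smallest nontrivial unipotent character has $p$-part $|S|_p/q^{O(\mathrm{rank})}$.

For $\lambda\ne1$, take an $F$-stable Levi subgroup $\mathbf M$ of type $A_{n-1}$ if $\mathbf G$ has type $A_n$. In the other types, delete the minuscule nodes. Then $Z(\mathbf G)\cap[\mathbf M,\mathbf M]=1$ and $v|S|\ll v|\mathbf M^F|$. So $\lambda$ extends to a linear character of $\mathbf M^F$, dual to some $s\in Z(\mathbf M^*)^F$. The Lusztig series of $s$ lies over $\lambda$. A member corresponding to the Steinberg character of the centraliser of $s$ has degree divisible by $|\mathbf M^F|_p$. ∎

Let $b$ be a block of a quasi-simple group $L$ with $p'$-centre. Call a $p$-subgroup $X\le\mathrm{Aut}(L)$ *admissible* if it fixes $b$ and $\mathrm{Br}_X(b)\ne0$. Subgroups of admissible groups are admissible. The admissible subgroups of $\mathrm{Inn}(L)$ are the images of the subgroups of defect groups.

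**Proposition 3.2.** *Suppose that $b$ has a nonabelian defect group $D$. There is $\xi\in\mathrm{Irr}(b)$ such that $a(X)\ll e(b)$ for every admissible $X$ fixing $\xi$. In particular $a(D)\ll e(b)$.*

*Proof.* By (Q1), $e(b)\ge1$, so additive constants are harmless. Put $S=L/Z(L)$. We may discard finitely many $S$, and by (Q3) all $S$ with $v|S|<n_0$. We may assume that $L$ is the largest perfect central $p'$-extension of $S$.

**Case 1: $S$ is alternating.** Let $b$ lie under an ordinary or spin block of weight $w$. Then $D$ embeds in a Sylow subgroup of $S_{pw}$, so $a(X)\le v(w!)+1$.

Take a $p$-quotient or $\bar p$-quotient whose only nonempty component is an ordinary partition $\nu$ of $w$. By the hook and bar formulae [Ol], the corresponding character has height $v(\chi^\nu(1))$. So $e(b)\ge\mu(w)-1$, and Lemma 3.1(a) applies.

**Case 2: $S$ has characteristic $p$.** Here $D$ is a Sylow subgroup, and $\mathrm{Irr}(b)$ consists of all non-Steinberg characters over one central character [Hu]. As $D$ is nonabelian, $S\neq\mathrm{PSL}_2(p^f)$. So $v|X|\le2v|S|\ll e(b)$ by Lemma 3.1(b).

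In the remaining cases $L=G/Z(G)_p$, where $G=\mathbf G^F$ is of simply connected type in characteristic $r\ne p$, with field parameter $q$. Let $\hat b$ be the block of $G$ dominating $b$. We use the fact that a Sylow $p$-subgroup of a finite reductive group normalises an $F$-stable maximal torus.

The standard Frobenius map $F_r$ generates a cyclic subgroup $\Phi$ of index at most 6 in $\mathrm{Aut}(S)/\mathrm{Inndiag}(S)$. The following criterion is a quantitative form of the construction in [MS, §5.1].

> **(∗)** Let $Q$ be an even power of $r$ such that $p\mid Q-1$ and $|\Phi|$ divides $\log_rQ$. Let $t\neq1$ be the $p$-part of the semisimple label of $\xi$. Suppose that $v(o(t))\ge v(Q-1)-O(1)$, and that $t$ is $\mathbf G^*$-conjugate to only boundedly many of its powers. Then $v|X:X\cap\mathrm{Inndiag}(S)|$ is bounded for every $p$-group $X$ fixing $\xi$.

To see this, let the image of $X$ meet $\Phi$ in $\langle F_r^j\rangle$, of order $p^k=|\Phi|/j$. Inner-diagonal automorphisms preserve Lusztig series, so $t$ is conjugate to $t^{r^j}$. Hence $o(t)$ divides $r^{jm}-1$ for a bounded $m\ge1$. As $Q$ is a power of $r^{jp^k}$,
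$$v(o(t))+k\le v(Q^m-1)=v(Q-1)+v(m).$$
So $k$ is bounded.

**Case 3: $\mathbf G$ has rank at most 8.** Here $a(X\cap\mathrm{Inndiag}(S))$ is bounded. If $v|D|$ is bounded, then so is $a(X)$, because $\mathrm{Out}(S)$ has a cyclic subgroup of bounded index. So assume that $v|D|$ is large. It suffices to verify (∗).

Take $\chi\in\mathrm{Irr}(\hat b)$ of height zero. We have [DM, Chapter 12]
$$\mathrm{reg}_G=\frac1{|W|}\sum_{w\in W}\pm|G:T_w|_{r'}\,R_{T_w}^G(\mathrm{reg}_{T_w}).$$
Taking the inner product with $\chi$ gives a torus $T=T_w$ with $\langle\chi,R_T^G(\mathrm{reg}_T)\rangle\ne0$ and $v|T|\ge v|D|-v|W|$. So for some $\vartheta\in\mathrm{Irr}(T)$ of $p'$-order, the function $\sum_{\eta\in\mathrm{Irr}(T_p)}R_T^G(\vartheta\eta)$ has a nonzero $\hat b$-component.

For each $\eta$, this function is $|T|_p$ times the truncation of $R_T^G(\vartheta\eta)$ to $p$-regular elements. Truncation commutes with projection onto blocks. Therefore every $R_T^G(\vartheta\eta)$ has a constituent in $\hat b$. Choose $\eta$ of largest order subject to being trivial on $Z(G)_p$, and let $\xi$ be such a constituent. Then $\xi\in\mathrm{Irr}(b)$ and $o(t)=o(\eta)>1$.

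The eigenvalues of $wF$ on the character lattice have the form $q\zeta$ with $\zeta^\delta=1$, where $\delta$ is a bounded multiple of 12. Put $Q=q^\delta$. As $v|T|$ is large, some eigenvalue has $v(q\zeta-1)>1$. The other factors of $\prod_{\zeta'^\delta=1}(q\zeta'-1)=\pm(Q-1)$ then have valuation at most 1.

The group $T$ is isomorphic to the cokernel of $wF-1$, so its exponent is divisible by $q\zeta-1$. Hence $v(o(t))\ge v(Q-1)-O(1)$. Finally, $t$ is conjugate to at most $|W|$ of its powers. So (∗) applies.

Now let $\mathbf G$ be classical of rank greater than 8. Take a regular embedding $\mathbf G\le\tilde{\mathbf G}$, with $\tilde G=\mathrm{GL}_n(\epsilon q)$ in type $A$. Let $\tilde b$ be a block of $\tilde G$ covering $\hat b$. Let $\tilde D$ be its defect group and $s$ its semisimple $p'$-label, and put $\mathbf C=C_{\tilde{\mathbf G}^*}(s)$.

**Case 4: $p$ is odd, and $p\nmid q-\epsilon$ in type $A$.** By [MS, Proposition 5.1], which extends [MNST, Proposition 4.8], a field automorphism of order $p$ moves some Lusztig series meeting any given block of noncentral defect. Choose $\xi$ in such a series, or arbitrarily if $p\nmid|\Phi|$. Then $X\le\mathrm{Inn}(L)$. As $p\nmid|Z(G)|$, we have $e(b)=e(\tilde b)$. So it suffices to show that $a(\tilde D)\ll e(\tilde b)$.

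By [En, Theorem 1.4], there is a height-preserving bijection from $\mathrm{Irr}(\tilde b)$ to the characters of a unipotent block $c$ of $\mathbf H^F$, where $\mathbf H$ is dual to $\mathbf C$. The two blocks have isomorphic defect groups.

Write $\mathbf H_{\rm ad}^F=\prod H_i$, with one factor for each $F$-orbit of simple components. Let $c_i$ be the unipotent block of $H_i$ corresponding to $c$. The group $Z(\mathbf H)/Z(\mathbf H)^\circ$ is a 2-group, so the image of $\mathbf H^F$ has $p'$-index in $\prod H_i$. Hence $e(c)\ge\sum e(c_i)$.

Let $W_i$ be the relative Weyl group of the cuspidal pair labelling $c_i$. A defect group of $c$ is an extension of an abelian group by a Sylow $p$-subgroup of $\prod W_i$ [CE1]. So $a(\tilde D)\le\sum v|W_i|$. The unipotent characters of $c_i$ have heights $v(\phi(1))$ for $\phi\in\mathrm{Irr}(W_i)$; see [MS, proof of Proposition 5.4].

Each $W_i$ is $G(d,1,w)$ or $G(2d,2,w)$ with $p\nmid d$, and maps onto $S_w$. So $v|W_i|\ll e(c_i)$ by Lemma 3.1(a), unless $p=w=3$. In that case $v|W_i|=1$. Either $W_i$ has a character of degree 3, or $c_i$ is the principal block of $\mathrm{PGL}_3(\epsilon_iq_i)$ with $3\mid q_i-\epsilon_i$ and has nonabelian defect groups. Either way $e(c_i)\ge1$. Summing over $i$ finishes this case.

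**Case 5: $p=2$, or type $A$ with $p\mid q-\epsilon$.** Now $\mathbf C$ is a Levi subgroup. The block $\tilde b$ is the union of the series of $st$, for all $p$-elements $t\in\mathbf C^F$. Its defect group $\tilde D$ is a Sylow subgroup of the dual Levi subgroup. See [FS], [CE2, Theorem 21.14] and [BDR].

The blocks covering $\hat b$ differ by linear characters. So admissibility puts $X\cap\mathrm{Inndiag}(S)$ inside the image of a conjugate of $\tilde D$.

Write $[\mathbf C,\mathbf C]^F=\prod C_i$, a direct product of groups of simply connected type, with Weyl groups $W_i$. Then $a(\tilde D)\le\sum v|W_i|$. With at most one exception, $C_i=\mathrm{SL}_m(\epsilon_iq_i)$ with $p\mid q_i-\epsilon_i$. We choose $t_i\in C_i$ and a unipotent character $\psi_i$ of its centraliser.

* For $\mathrm{SL}_m$, except when $m=p\le3$, take $t_i=1$. The $q$-hook formula shows that the unipotent character labelled by $\nu$ has valuation at least $v(\chi^\nu(1))$. So we can take $v(\psi_i(1))\ge\mu(m)$.
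* For $m=p=2$, take $t_i$ of order 4. For $m=p=3$, take $t_i$ with the three cube roots of unity as eigenvalues. Then $p$ divides the class size of $t_i$. Take $\psi_i=1$.
* The exceptional factor occurs only for $p=2$, and is symplectic or a spin group of rank $m$. Here $v|W_i|\le2m$. If $m\le5$, take $t_i=1$ and $\psi_i=1$. Otherwise take $t_i$ of order dividing 8 whose eigenvalues on the natural module are 1 and $\pm\sqrt{-1}$, the last two each with multiplicity $m'=2\lfloor(m-1)/2\rfloor$. Its centraliser has a component of type $A_{m'-1}$, so we can take $v(\psi_i(1))\ge\mu(m')$.

Let $t=(t_i)$, and let $\tilde\chi\in\mathrm{Irr}(\tilde b)$ have Jordan label $(st,\otimes\psi_i)$. Its height is $v|t^{\mathbf C^F}|+\sum v(\psi_i(1))$. So $a(\tilde D)\ll1+h(\tilde\chi)$.

Since $t\in[\tilde{\mathbf G}^*,\tilde{\mathbf G}^*]$, the character $\tilde\chi$ is trivial on $Z(G)_p$ and lies over some $\chi\in\mathrm{Irr}(b)$. The $p$-part of $\tilde\chi(1)/\chi(1)$ is at most the number of central $z$ for which $tz$ is conjugate to $t$. Such $z$ lie in the centre of $[\tilde{\mathbf G}^*,\tilde{\mathbf G}^*]$ and have order dividing $o(t)$. There are at most 8 of them, so $h(\chi)\ge h(\tilde\chi)-3$. Thus $a(\tilde D)\ll e(b)$.

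It remains to choose $\xi$. As $D$ is nonabelian, $\mathbf C$ is not a torus. In a fundamental $\mathrm{SL}_2$-subgroup of $C_1$, take a new element $t$ with eigenvalues $\zeta^{\pm1}$, where $\zeta$ has order $\max\{(q-1)_p,(q+1)_p\}$. As above, the series of $st$ yields a character $\xi\in\mathrm{Irr}(b)$.

Geometrically, $t=\prod_j\alpha_j^\vee(\zeta^{\pm1})$ for pairwise orthogonal roots $\alpha_j$. By Bessel's inequality, its eigenvalues in the adjoint representation lie in $\{\zeta^i:|i|\le8\}$, and they include $\zeta^2$. So its image in $\mathbf G^*$ is conjugate to at most 34 of its powers. Now (∗) applies with $Q=q^2$. ∎

## 4. Large composition factors

Define two functions on finite groups, additive over composition factors, by the following values on simple groups.

* $\Psi_{\rm alt}(A_n)=\max\{0,\,v|A_n|-v|A_{n_0}|\}$.
* $\Psi_{\rm Lie}(S)=v|S|$ if $S\ne\mathrm{PSL}_2(p^f)$ has Lie type in characteristic $p$ and $v|S|\ge n_1$.

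All other values on simple groups are zero. For $n\ge n_1$ we have $v|A_n|\le2\Psi_{\rm alt}(A_n)$.

In this section, either $\Psi=\Psi_{\rm alt}$ and $\pi$ is the set of all primes, or $\Psi=\Psi_{\rm Lie}$ and $\pi=p'$. Put $\Theta(X)=2v|X|-\Psi(X)$. This function is additive along normal series, and $v|X|\le\Theta(X)\le2v|X|$.

For $K\trianglelefteq G$, call $T\le G$ *$K$-good* if $\Theta(TK/K)\le\Theta(G/K)$. Equivalently,
$$\Psi(G/K)\le\Psi(TK/K)+2v|G:TK|.\tag{4.1}$$
A $(T\cap K)$-good subgroup of a $K$-good subgroup $T$ is $K$-good.

**Lemma 4.1.** *In each of the following actions of $G$, some point has a $K$-good stabiliser.*

*(a) An affine action on a space $\mathcal A$ under a $\pi$-group $W$.*

*(b) A product action on $\prod\Delta_i$, where $G$ permutes the sets $\Delta_i$, and the stabiliser of each $\Delta_i$ induces a solvable group on it and has an orbit of $\pi$-length.*

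*Proof.* First, (a) for all subgroups of $G$ implies (b) for $G$. Replace the $\Delta_i$, equivariantly, by orbits of $\pi$-length. Each nontrivial one has a primitive quotient, which is an affine space by solvability. Apply (a) to the product of these quotients. Then repeat with the stabiliser acting on the product of the fibres, which have $\pi$-size.

We prove (a) by induction on $|G|$ and then on $|W|$. By passing first to a quotient space and then to a fibre, we may assume that $W$ is irreducible. We may also assume that $G$ is faithful and has no fixed point. If $G$ contains a nontrivial translation, then $G=W\rtimes G_a$, and $G_a$ is good.

Otherwise $W$ is faithful and $H^1(G,W)\ne0$. By [AS, Theorem 3], $N=F^*(G)$ is a direct product of conjugate nonabelian simple groups $L_1,\dots,L_t$. Moreover $W=\bigoplus W_i$, where $W_i=[W,L_i]$ is centralised by $C_G(L_i)$. Accordingly $\mathcal A=\prod\mathcal A_i$. The group $G/N$ acts on the product of the sets of $L_i$-orbits on $\mathcal A_i$, and the groups induced on the factors are solvable.

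Take $a_1\in\mathcal A_1$ whose $N_G(L_1)$-orbit has $\pi$-length. By (b) for $G/N$, there is $a\in\mathcal A$ such that all coordinates of $a$ are conjugate to $a_1$ and $G_aN$ is $KN$-good. If $K\ne1$, then $N\le K$ and we are done. If $K=1$, we are done provided that $\Theta(L_{a_1})\le\Theta(L)$, where $L=L_1$. This is automatic if $\Psi(L)=0$.

Suppose that $\Psi=\Psi_{\rm alt}$ and $L=A_n$ with $n>n_0$. Now every $a_1$ is allowed. If all constituents of $W_1$ come from the natural permutation module, their restrictions to $A_{n-1}$ are summands of its permutation module. Shapiro's lemma gives $H^1(A_{n-1},W_1)=0$. So some stabiliser is $A_{n-1}$ or $A_n$, and $\Theta(A_{n-1})\le\Theta(A_n)$.

Otherwise $|W_1|\ge2^{n^2/5}$. If $x\in L$ moves at least $n/6$ letters, then $\log|x^L|\gg n\log n$. By (Q4), boundedly many conjugates of $x$ generate $L$. So $|W_1:C_{W_1}(x)|>n!$, and some $a_1$ is fixed by no such $x$. A Sylow $p$-subgroup of $L_{a_1}$ then moves fewer than $n/3$ letters, since on average its elements move at least half of its support. Thus $2v|L_{a_1}|\le v|L|$, which suffices.

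Finally suppose that $\Psi=\Psi_{\rm Lie}$, $\Psi(L)>0$ and $K=1$. Each $1\neq x\in L$ has a generating set of at most $\log_2|L|$ conjugates. By (Q5), $|W_1:C_{W_1}(x)|>|L|$. So $N_a=1$ for some $a\in\mathcal A$. By (Q3), $\Theta(G_a)\le2v|G/N|\le v|G|\le\Theta(G)$. ∎

These actions arise as follows. Let $N\le M$ be normal in $G$, and let $\theta\in\mathrm{Irr}(N)$. If $M/N$ is abelian, then $\mathrm{Irr}(M|\theta)$ is an affine space under a quotient of $\mathrm{Irr}(M/N)$, and $G_\theta$ acts affinely. If $\theta$ is invariant and $M/N=\prod S_i/N$ with nonabelian simple factors, then $\mathrm{Irr}(M|\theta)=\prod\mathrm{Irr}(S_i|\theta)$. Here $N_G(S_i)$ acts on the $i$th factor through the solvable group $\mathrm{Out}(S_i/N)$.

**Lemma 4.2.** *Let $\Psi=\Psi_{\rm alt}$, let $N\le M\le K$ be normal in $G$, and let $\theta\in\mathrm{Irr}(N)$ be invariant. Then some $\phi\in\mathrm{Irr}(M|\theta)$ has a $K$-good stabiliser.*

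*Proof.* Induct on $|M:N|$. Lemma 4.1 gives a suitable character $\phi_1$ for a chief factor $M_1/N\le M/N$. Apply induction to $M_1\le M_{\phi_1}\le K_{\phi_1}$ in $G_{\phi_1}$, and induce the resulting character to $M$. ∎

**Proposition 4.3.** *Let $Z\le Z(G)$ and $\lambda\in\mathrm{Irr}(Z)$. Then $\Psi_{\rm alt}(G)\ll e(G|\lambda)$. If $p\nmid|Z|$, then also $\Psi_{\rm Lie}(G)\ll e(G|\lambda)$.*

*Proof.* We show that $\Psi(G)\le\kappa\,e(G|\lambda)$, for a large absolute $\kappa\ge2$, by induction on $|G:Z|$. Let $N/Z$ be a chief factor.

Suppose that $\Psi(N)>0$, and put $C=C_G(N)$. Then $e(G|\lambda)\ge e(C|\lambda)+e(N|\lambda)$. By (Q3) and Lemma 3.1(b), $\Psi(G/C)\le2v|N/Z|\le\kappa\,e(N|\lambda)$. Apply induction to $C$.

Suppose that $\Psi(N)=0$. It suffices to find $\theta\in\mathrm{Irr}(N|\lambda)$ with $N$-good stabiliser and, in the Lie case, with cohomology class of $p'$-order. We can then apply induction to $(G_\theta)^\dagger$ and use (4.1). For $\Psi_{\rm alt}$, Lemma 4.2 provides $\theta$.

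For $\Psi_{\rm Lie}$, take $\theta=\lambda\times1$ if $N/Z$ is a $p$-group. Use Lemma 4.1(a) if $N/Z$ is an abelian $p'$-group. Otherwise $N/Z=\prod S_i/Z$ is nonabelian. Inducing $\lambda\times1$ from $Z$ times a Sylow $p$-subgroup shows that $N_G(S_i)$ has an irreducible character of $p'$-degree over $\lambda$. Its constituents on $S_i$ have $p'$-degree and form an orbit of $p'$-length. Apply Lemma 4.1(b) to these orbits. The resulting $\theta$ has $p'$-degree and $p'$-determinantal order. ∎

## 5. Permutation groups

**Lemma 5.1.** *Let $H\le\mathrm{Sym}(\Omega)$, and suppose that $v|H:H_\Sigma|\le e$ for every subset $\Sigma\subseteq\Omega$. Then $H$ has a normal subgroup $H_0$, with all orbits of size at most $n_1^2$, such that $v|H:H_0|\ll e+\Psi_{\rm alt}(H)$.*

*Proof.* Choose a maximal chain of block systems on each orbit. This gives a rooted forest with leaves $\Omega$. The stabiliser of each inner vertex is primitive on its children. Call the vertex *giant* if this primitive group is $A_m$ or $S_m$ of degree $m\ge n_1$. Call a vertex *big* if it has at least $n_1$ leaves below it.

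A primitive group of degree greater than 32 that does not contain the alternating group has a subset with trivial stabiliser [Se]. So at a non-giant vertex, the children can be coloured with exactly $j$ colours, for some $2\le j<n_1$, so that only the identity of the primitive group preserves the colouring.

Working upwards, we attach to each big vertex $n_1$ sets of leaves below it, pairwise inequivalent under its stabiliser. We transport these sets along $H$-orbits of vertices.

* If the children are not big, take sets of sizes $1,\dots,n_1$.
* If the children are big, regard their $n_1$ sets as colours. At a giant vertex, take the constant colourings. At a non-giant vertex, take the colouring above with $n_1$ different sets of $j$ colours. This is possible since $\binom{n_1}{j}\ge n_1$.

Choosing one set at each big root gives $\Sigma\subseteq\Omega$. If an element of $H_\Sigma$ fixes a non-giant vertex with big children, it fixes all those children.

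There is a second set $\Sigma'$ with the same property for the big non-giant vertices that have at least $n_1$ children, none of them big. Below each such vertex, let $\Sigma'$ be the union of a set of children with trivial stabiliser.

Consider the big vertices that have big children or have at least $n_1$ children. Let $H_0$ be the kernel of the action on all their children. Its orbits have size at most $n_1^2$. Treating the orbits of these vertices from the top down gives a normal series from $H$ to $H_0$.

Each factor belonging to non-giant vertices is avoided by $H_\Sigma$ or by $H_{\Sigma'}$. These factors contribute at most $2e$ to $v|H:H_0|$. A nontrivial factor $Y$ belonging to giant vertices is a subdirect product of groups $A_m$ or $S_m$. Hence $A_m^k\le Y\le S_m^k$ for some $k$, and $v|Y|\ll\Psi_{\rm alt}(Y)$. ∎

## 6. Groups with a self-centralising normal $p$-subgroup

This section proves the following result.

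**Theorem 6.1.** *Let $Z\le Z(G)$ be a $p'$-group and $\lambda\in\mathrm{Irr}(Z)$. Suppose that $X=G/Z$ satisfies $F^*(X)=O_p(X)$. Then $v|X:O_p(X)|\ll e(G|\lambda)$. Consequently $\beta(P)\ll e(G|\lambda)$ for $P\in\mathrm{Syl}_p(X)$.*

The second assertion follows from the first, since $\beta(O_p(X))\le e(G|\lambda)$.

For a finite group $X$, let $\mathcal E(X)$ be the minimum of $e(G|\theta)$ over all $N\trianglelefteq G$ with $G/N\cong X$ and all $\theta\in\mathrm{Irr}(N)$, invariant or not. Put
$$\mathcal F=\mathcal E+\Psi_{\rm alt}+\Psi_{\rm Lie}.$$
Choosing characters in two stages shows that, for $Y\trianglelefteq X$,
$$\mathcal F(X)\ge\mathcal F(Y)+\mathcal F(X/Y),\tag{6.1}$$
and likewise for $\mathcal E$. By (Q2), $\mathcal E(X)\ge1$ if $X$ has nonabelian Sylow $p$-subgroups. By Proposition 4.3,
$$\mathcal F(G/Z)\ll e(G|\lambda)\quad\text{whenever } Z \text{ is a central } p'\text{-subgroup}.\tag{6.2}$$

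There are a subgroup $T\le X$, a central extension $T^\dagger$ and a character $\lambda$ of its kernel with $\mathcal E(X)=v|X:T|+e(T^\dagger|\lambda)$. Let $V\trianglelefteq X$ be an elementary abelian $p$-group, and put $\bar T=TV/V$. Let $\mathcal A$ be the set of irreducible characters over $\lambda$ of the preimage of $V\cap T$.

Let $R$ be the radical of the commutator form on $V\cap T$. The characters in $\mathcal A$ have degree $|V\cap T:R|^{1/2}$, and they form an affine space under $\mathrm{Irr}(R)$ on which $\bar T$ acts. Thus, for $a\in\mathcal A$ and $x\in\bar T$,
$$|\mathcal A|=|R|\ge|V|p^{-2\mathcal E(X)},\qquad v|X/V:\bar T_a|\le\mathcal E(X),\qquad|\mathrm{Fix}_{\mathcal A}(x)|\le|C_V(x)|.\tag{6.3}$$

**Lemma 6.2.** *Put $J=X/C_X(V)$. Let $\mathcal S$ be the set of elements of $X/V$ whose image in $J$ has order $p$. Suppose that $m\ge\max\{|\mathcal S|,|J|_p\}$, and that $|V:C_V(x)|>m^2$ for all $x\in\mathcal S$. Then $v|J|\le2\mathcal E(X)$.*

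*Proof.* We may assume that $p^{2\mathcal E(X)}<m$. By (6.3), some $a\in\mathcal A$ is fixed by no element of $\mathcal S\cap\bar T$. The image of $\bar T_a$ in $J$ is then a $p'$-group, so $v|J|\le\mathcal E(X)$. ∎

**Lemma 6.3.** *Suppose that $V\ne0$ and that $X/V$ is a central product of groups $\mathrm{(P)SL}_2(p^{f_i})$, $1\le i\le k$, with all $f_i\ge n_1$. Suppose that no factor has a nonzero fixed vector in $V$. Then $\sum f_i\ll\mathcal E(X)$.*

*Proof.* We may assume that $V$ is irreducible. Let $f=\max f_i$ and $q=p^f$. By Zsigmondy's theorem, a nontrivial $\mathbb F_p\mathrm{SL}_2(q)$-module has dimension at least $2f$. Tensor decomposition over $\bar{\mathbb F}_p$ then gives $\dim V\ge2^kf$. Also $|X/V|\le p^{3kf}$. For large $k$, Lemma 6.2 applies by (Q4).

For bounded $k$, it suffices to treat a single factor $L=X/V=\mathrm{(P)SL}_2(q)$, again with $V$ irreducible. Suppose that $\mathcal E(X)<f/10$. By Dickson's theorem, a proper subgroup of $L$ whose order has $p$-part greater than $\sqrt q$ lies in a unique Borel subgroup.

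If $\bar T\ne L$, then $T$ has a normal Sylow $p$-subgroup. Every irreducible character of this subgroup is a constituent of some $\eta\bar\eta'$, where $\eta,\eta'$ are irreducible characters of its preimage lying over $\lambda$. So $\beta(P)\le2\mathcal E(X)$ for $P\in\mathrm{Syl}_p(X)$. However, a nontrivial character of $V$ fixed by a Sylow subgroup opposite to $P/V$ has a regular $P/V$-orbit. So $\beta(P)\ge f$, a contradiction.

Hence $\bar T=L$. Irreducibility and (6.3) give $R=V$ and $T=X$. Each point stabiliser is $L$ or lies in a Borel subgroup. A nonsplit torus fixes a point by coprimeness, so $L$ fixes a point. If $L=\mathrm{SL}_2(q)$, the fixed character extends because $L$ has trivial multiplier. Multiplying by the Steinberg character then gives $\mathcal E(X)\ge f$.

So $L=\mathrm{PSL}_2(q)$ with $q$ odd, and we may identify $\mathcal A$ with $W=\mathrm{Irr}(V)$. For a Borel subgroup $Y$, let $W_Y$ consist of 0 and the vectors whose stabiliser lies in $Y$. Any two such vectors are fixed by a common nontrivial unipotent element of $Y$, so $W_Y$ is a subspace. These subspaces partition the nonzero vectors.

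An involution $x$ has $C_W(x)\ne0$. It therefore lies in a Borel subgroup, and hence in exactly two, which $C_L(x)$ interchanges. This makes $C_W(x)$ a union of two proper subspaces, which is impossible. ∎

**Lemma 6.4.** *Let $H\le\mathrm{GL}(V)$ be irreducible over $\mathbb F_p$, with $V$ homogeneous for every normal subgroup.*

*(a) If $J$ is subnormal in $H$, then $v|J|\ll\mathcal F(V\rtimes J)$.*

*(b) Suppose that $V\trianglelefteq X$, that $X$ induces $H$ on $V$, and that $X/V$ is semisimple with every component acting nontrivially. Then $v|H|\ll\mathcal F(X)$.*

*Proof.* Let $A$ be a maximal abelian normal subgroup of $H$. It is a cyclic $p'$-group and spans a field $\mathbb F_q$. Write $q=p^f$ and $|V|=q^n$, and put $H^0=C_H(A)$. Then $H/H^0$ embeds in $\mathrm{Gal}(\mathbb F_q/\mathbb F_p)$.

Every characteristic abelian subgroup of $F=F(H^0)$ lies in $A$. So $F$ is a $p'$-group of class at most 2 with centre $A$. No component of $H$ has a nonzero fixed vector.

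Let $E_1$ be the product of the components whose simple quotient $S$ is $A_m$ with $m\ge\max(n_1,p)$, or has Lie type in characteristic $p$ with $v|S|\ge n_1$. Put $H_2=C_{H^0}(E_1)$. Then $F^*(H_2)$ is the product of $F$ and the remaining components, and $H_2/A$ acts faithfully on it.

**Step 1: the group $H_2$.** For a component $L$, let $d(L)$ be the least degree of a nontrivial irreducible projective representation over $\bar{\mathbb F}_p$. Tensor decomposition gives
$$n\ge d:=|F:A|^{1/2}\prod_{L\le H_2}d(L).$$
Call $L\le H_2$ *special* if $L/Z(L)=A_m$ with $n_1\le m<p$. Let $d_1$ be the largest $d(L)$ for special $L$, or 1 if there is none. Put $u=d/d_1$. Then $H_2$ has at most $1+\log_2u$ components.

For special $L$, we have $\log_p|\mathrm{Aut}(L)|\le m\ll d_1$ and $p\nmid|\mathrm{Aut}(L)|$. For the other components of $H_2$, we have $\log_p|\mathrm{Aut}(L)|\ll\log^2d(L)$. This follows from (Q5) in cross characteristic, and otherwise the left side is bounded. The group induced on $F$ has order at most $|F:A|^{1+\log_2|F:A|}$. Therefore
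$$\log_p|H_2:A|\ll d_1\log^2(2u)\ll n.\tag{6.4}$$
Moreover, $v|H_2|$ is bounded if $u$ is bounded.

Let $x\in H_2$ have order $p$. We claim that $\dim[V,x]\gg\dim V/\log(2u)$. There are three possibilities.

* If $x$ does not centralise $F$, then by coprime action some $y=[x,g]$ with $g\in F$ is noncentral in $F$. It is conjugate to a nontrivial scalar multiple of itself, so $\dim C_V(y)\le\frac12\dim V$.
* If $x$ moves a component $L=\langle l_1,l_2\rangle$, take a noncentral $l\in L$. The group $U=\langle[x,l_1],[x,l_2]\rangle$ induces all inner automorphisms on $L$, and $\langle U,U^l\rangle\ge L$. So six conjugates of $x$ generate a group containing $L$.
* Otherwise $x$ induces an automorphism of order $p$ on a non-special component, and (Q4) and (Q5) apply.

This proves the claim. Comparing it with (6.4) shows that either $v|H_2|$ is bounded, or $|V:C_V(x)|>|H_2:A|^4$ for all $x\in H_2$ of order $p$.

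The group $H_2$ has at most $|H_2:A|$ elements of order $p$. So (Q2) in the first case, and Lemma 6.2 in the second, give
$$v|X_2/C_{X_2}(V)|\ll\mathcal E(X_2)\tag{6.5}$$
whenever $V\trianglelefteq X_2$, the group $X_2$ induces a subgroup of $H_2$, and $|C_{X_2}(V):V|\le|H_2:A|$.

**Step 2: part (b), and the linear part of (a).** For (b), split the components of $X/V$ into three sets. Those not mapping into $E_1$ are covered by (6.5) and the multiplier bound in (Q3). Those of type $\mathrm{PSL}_2$ mapping into $E_1$ are covered by Lemma 6.3. The others are counted by $\Psi_{\rm alt}+\Psi_{\rm Lie}$. This proves (b).

For (a), put $X=V\rtimes J$ and $J^0=J\cap H^0$. Let $E_J$ be the product of the components of $E_1$ lying in $J$. The other components of $E_1$ centralise $J$. So $J^0/(J\cap H_2)$ embeds in $\mathrm{Aut}(E_J)$. As in (b), $v|E_J|\ll\mathcal F(X)$. Now (Q3) and (6.5) give $v|J^0|\ll\mathcal F(X)$.

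Each simple quotient $S$ of $E_J$ satisfies $\log_p|\mathrm{Aut}(S)|\ll n\,v|S|$. For $S=A_m$ this holds because $m\ll n$ and $\log_pm\ll v|S|$. There are at most $\log_2n$ components. Together with (6.4), this gives
$$\log_p k\ll n\mathcal F(X),\qquad\text{where }k=|J^0:J\cap A|.$$

**Step 3: field automorphisms.** Put $c=v|J:J^0|$, and suppose that $c>C_0\mathcal F(X)$ for a large absolute $C_0$. Then $\mathcal F(X)\ge1$ by (Q2), so $c$ is large. Since $f\ge2^c$, both $k$ and $p^{2\mathcal E(X)}$ are at most $|V|^{1/100}$.

Let $\sigma\in J/J^0$ have order $p^3$. With the notation of (6.3), let $\mathcal S$ be the set of elements of $\bar T$ inducing $\sigma$. It is a union of at most $k$ cosets of $A_T=A\cap\bar T$. A subgroup of $\bar T$ disjoint from $\mathcal S$ has index in $J$ of valuation at least $c-2>\mathcal E(X)$.

Each $x\in\mathcal S$ is $\sigma$-semilinear, so $|C_V(x)|\le|V|^{1/8}$. If $|A_T|\le|V|^{1/2}$, then some point of $\mathcal A$ is fixed by no element of $\mathcal S$. This contradicts (6.3).

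Otherwise $A_T$ is a nontrivial scalar group. It fixes a unique point of $\mathcal A$, and this character is $T$-invariant. Clifford theory over it gives a central extension of $\bar T$ and a central character. The characters of the preimage of the cyclic group $A_T$ that lie over this central character form an affine space under $\mathrm{Irr}(A_T)$.

The group $A_T$ acts trivially on this space, and each $x\in\mathcal S$ fixes at most $q^{1/8}$ points. Since $kq^{1/8}<|A_T|$, some stabiliser is disjoint from $\mathcal S$. But its index in $J$ has valuation at most $\mathcal E(X)$, a contradiction. ∎

**Lemma 6.5.** *Theorem 6.1 holds if $X=V\rtimes H$, where $H$ is faithful and completely reducible on $V$.*

*Proof.* Suppose that $J$ acts faithfully on a direct sum $U=\bigoplus U_i$ of $J$-modules. Let $J_i$ be the group induced on $U_i$ by the centraliser of $U_1\oplus\dots\oplus U_{i-1}$. Then $U\rtimes J$ has a normal series with factors $U_i\rtimes J_i$. So
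$$v|J|=\sum v|J_i|,\qquad\sum\mathcal F(U_i\rtimes J_i)\le\mathcal F(U\rtimes J).\tag{6.6}$$

Write $V=\bigoplus_{\omega\in\Omega}V_\omega$, where $H$ permutes the summands and each stabiliser is irreducible and primitive on its summand. Every subset of $\Omega$ is the support of a character of $V$, and the preimage of $V$ in $G$ is $Z\times V$. So Lemma 5.1 applies with $e=e(G|\lambda)$. Together with (6.2), it gives $H_0\trianglelefteq H$ with bounded orbits on $\Omega$ and $v|H:H_0|\ll e$.

Apply (6.6) to $H_0$, taking for the $U_i$ the sums over its orbits. Each $J_i$ has a normal subgroup $J_i^0$ of bounded index that fixes every summand of $U_i$. Apply (6.6) again to $J_i^0$ and these summands. The groups that arise are subnormal in primitive groups. So Lemma 6.4(a) gives $v|J_i^0|\ll\mathcal F(U_i\rtimes J_i)$.

By (Q2), the same bound holds for $v|J_i|$. Summing gives $v|H_0|\ll\mathcal F(X)\ll e$. ∎

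**Lemma 6.6.** *If $X$ has no components and $X/O_p(X)$ is semisimple, then $v|X:O_p(X)|\ll\mathcal F(X)$.*

*Proof.* We induct on $|X|$, keeping the constant of Lemma 6.4(b). Replacing $X$ by $O^p(X)$, we may assume that $X$ is perfect and nontrivial. Choose $N\trianglelefteq X$ maximal such that $\bar X=X/N$ is not semisimple.

A perfect subdirect product of semisimple groups is semisimple. So $\bar X$ has a unique minimal normal subgroup $V$. It is a noncentral $p$-group, and $\bar X/V$ is semisimple.

A component of $\bar X/V$ centralising $V$ would lift to a normal quasi-simple subgroup of $\bar X$. That subgroup would contain $V$ in its centre, and the perfect group $\bar X$ would induce inner automorphisms on it. Then $V$ would be central, which it is not.

Thus Lemma 6.4(b) applies, and gives $v|X:NO_p(X)|\ll\mathcal F(X/N)$. Apply induction to the preimage in $N$ of the layer of $N/O_p(N)$, which has $p'$-index in $N$. Then use (6.1). ∎

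*Proof of Theorem 6.1.* Put $Q=O_p(X)$ and $H=X/Q$. Let $E$ be the product of the components of $H$ of order divisible by $p$. By Lemma 6.6, (Q3) and (6.2),
$$v|H:C_H(E)|\le2v|E|\ll e(G|\lambda).$$
Passing to the preimage of $C_H(E)$, we may assume that $K=F^*(H)$ is a $p'$-group.

The group $H$ is faithful on $Q/\Phi(Q)$. Let $W$ be the direct summand $[Q/\Phi(Q),K]$, and let $V=W/\mathrm{rad}\,W$. Then $[W,C_K(V)]$ is a direct summand of $W$ lying in its radical, so it is zero. Hence $K$, and therefore $H$, is faithful on $V$.

Since $C_V(K)=0$, the Frattini argument shows that the quotient $V.H$ of $X$ splits. Apply Lemma 6.5. ∎

## 7. The action of a defect group on the components

In this section, when a block is given and $N$ is a normal subgroup, $e(N)$ denotes the largest height in the covered blocks of $N$.

**Proposition 7.1.** *Let $L\trianglelefteq G$ be quasi-simple with $p'$-centre. Let $B$ be a block of $G$, with defect group $D$, that covers a $G$-invariant block $b$ of $L$. Put $N=C_G(L)$ and $g=e(B)-e(N)$. Then $a(DN/N)\ll g$.*

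*Proof.* By Lemma 2.1 we may assume that $g\ge1$. Considering $NL$ gives $g\ge e(b)$.

Suppose that $b$ has nonabelian defect groups. Take $\xi$ as in Proposition 3.2, and take $\theta$ of height $e(N)$ in a covered block of $N$. Apply Lemma 2.1(a) to $\theta\xi\in\mathrm{Irr}(NL)$. A subgroup of index at most $p^g$ in $D$ then fixes a conjugate of $\xi$. Its image in $\mathrm{Aut}(L)$ is admissible, so Proposition 3.2 gives the result.

Now suppose that $b$ has abelian defect groups, so that $e(b)=0$. Metacyclic groups have $p$-length at most one. By (Q3), there are normal subgroups $NL\le U_0\le U_1$ of $G$ such that $U_0/NL$ is a $p'$-group, $U_1/U_0$ is a metacyclic $p$-group, and $v|G:U_1|\le4$.

Choose a $D$-invariant block $b_0$ of $U_0$, covered by $B$, with $\mathrm{Br}_D(b_0)\ne0$. Choose $\theta\in\mathrm{Irr}(N)$ of height $e(N)$ under $b_0$. For $U_0\le U\le U_0(D\cap U_1)$, the unique block $b_U$ covering $b_0$ has defect group $D\cap U$. As $U$ is subnormal in $G$, we have $e(b_U)\le e(B)$.

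Call $U$ *flat* if all of $\mathrm{Irr}(b_U|\theta)$ has height $h(\theta)$. The group $U_0$ is flat.

Suppose that $U$ is flat and $U\trianglelefteq U'$, with $U'/U$ cyclic and $U'$ in the same range. An orbit of length $p^j$ that meets $\mathrm{Irr}(b_U|\theta)$ gives a character of $b_{U'}$ of height $h(\theta)+j$. So $j\le g$. The subgroup between $U$ and $U'$ of index $\min(p^g,|U':U|)$ therefore fixes all of $\mathrm{Irr}(b_U|\theta)$. These characters extend to it, so it is flat.

Apply this first to a cyclic normal subgroup of $U_0(D\cap U_1)/U_0$ with cyclic quotient. Apply it again after adjoining a generator of that quotient. We obtain a flat $U$ with $v|D:D\cap U|\le2g+4$. By Lemma 2.1(b), $(D\cap U)N/N$ is abelian. ∎

For a $p$-group $Y$, let $\mho_k(Y)$ be the subgroup generated by all $p^k$th powers. We need the following fact.

> **(∗∗)** If $\beta(Y)\le k$, then $\mho_k(Y)$ is abelian and centralises every abelian normal subgroup $A$ of $Y$.

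Indeed, every irreducible representation of $Y$ is induced from a linear character of a subgroup containing $A$, of index at most $p^k$. Both $A$ and all $p^k$th powers act diagonally in it.

**Proposition 7.2.** *Let $E=L_1\cdots L_t\trianglelefteq M$ be semisimple with $p'$-centre, and suppose that the $M$-orbits on $\{L_i\}$ have size at most $n_1^2$. Let $B$ be a block of $M$, with defect group $P$, that covers an $M$-invariant block of $E$. Suppose that $D_i=P\cap L_i\ne1$ for all $i$. Then $P$ has a subgroup $R$, with $v|P:R|\ll e(B)$, that normalises every $L_i$ and induces an abelian group on $E$.*

*Proof.* For an orbit $\Delta$, let $L_\Delta$ and $D_\Delta$ be the products of the corresponding $L_i$ and $D_i$. Let $\pi_\Delta:M\to\mathrm{Aut}(L_\Delta)$ be the action.

We define normal subgroups $M=M_0>M_1>\dots>M_s$ of $M$. Given $M_j$, put $P_j=P\cap M_j$ and $k_j=\max_\Delta a(\pi_\Delta(P_j))$. Stop if $k_j=0$. Otherwise choose $\Delta_j$ attaining the maximum, and put $M_{j+1}=C_{M_j}(L_{\Delta_j})$. For every $\Delta$, the group $M_j$ either contains or centralises $L_\Delta$.

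Put $g_j=e(M_j)-e(M_{j+1})$. By Lemma 2.1, $g_j\ge1$. The subgroup of $M_j$ normalising all members of $\Delta_j$ has bounded index. The centraliser in it of each member contains $M_{j+1}$. Applying Proposition 7.1 to each member gives $k_j\ll g_j$. Hence $\sum k_j\ll e(B)$.

Let $A$ be the product of the Chermak–Delgado subgroups of the $D_i$. It is abelian and normal in $P$. Proposition 3.2 and additivity of heights give
$$v|P\cap E:A|\le2\sum a(D_i)\ll e(E)\le e(B).$$

Put $R=A\prod_{j=0}^s\mho_{k_j}(P_j)$, and fix $\Delta$. If $\pi_\Delta(P_j)\ne1$, then $\pi_\Delta(P_j)$ contains $\pi_\Delta(A)$ and all $\pi_\Delta(\mho_{k_l}(P_l))$ with $l\ge j$. By (∗∗), these are abelian normal subgroups, and $\pi_\Delta(\mho_{k_j}(P_j))$ centralises them. So $\pi_\Delta(R)$ is abelian. It centralises a nontrivial subgroup of each $D_i$ with $L_i\in\Delta$, so $R$ normalises every $L_i$.

Finally, $P_j/P_{j+1}D_{\Delta_j}$ embeds in $\mathrm{Out}(L_{\Delta_j})$. By (Q3), it has a subnormal series with boundedly many cyclic factors. Its quotient by the image of $\mho_{k_j}(P_j)$ therefore has order $p^{O(k_j)}$. Since $P_s\le R$,
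$$v|P:R|\ll v|P\cap E:A|+\sum k_j\ll e(B).\qquad∎$$

## 8. Proof of Theorem A

Put $e=e(B)$. By (Q1) we may assume that $e\ge1$.

The Fong–Reynolds and Külshammer–Puig reductions [KP] replace $B$ by a Morita equivalent block over $\mathcal O$ with an isomorphic defect group. The heights are unchanged. We may therefore assume that $B$ is *reduced* (see [Ea]). This means that every covered block of a normal subgroup $N$ is $G$-invariant, and that $N\le Z(G)O_p(G)$ if this block is nilpotent. In particular $Z=O_{p'}(G)$ is central. Write $b_N$ for the covered block of $N$.

Let $E=L_1\cdots L_t$ be the layer of $G$. Put $C=C_G(E)$, $K=\bigcap N_G(L_i)$ and $Y=O_p(Z(E))$. Then $K/CE$ is solvable and $F^*(C)=O_p(G)\times Z$. So $\mathrm{Irr}(b_C)=\mathrm{Irr}(C|\lambda)$ for some $\lambda\in\mathrm{Irr}(Z)$.

The block $b_i$ of $L_i$ covered by $b_E$ is not nilpotent, since otherwise the block of the normal closure of $L_i$ would be. Hence $D\cap L_i$ is noncentral in $L_i$. The dominated block $\bar b_i$ of $L_i/O_p(L_i)$ is also not nilpotent. A block whose characters all have the same degree is nilpotent [OT], so $\bar b_i$ has at least two character degrees.

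**Step 1. $D$ has a subgroup $R$ with $Y\le R\le K$ and $v|D:R|\ll e$ that induces an abelian group on $E$.**

Since $C_G(D\cap K)\le K$, the block $B$ is the only one covering $b_K$, and $DK/K$ is Sylow in $H=G/K$. Therefore
$$e(G|\theta)\le e\qquad\text{for all }\theta\in\mathrm{Irr}(b_K).\tag{8.1}$$

Let $\Sigma$ be a set of components. Choose a character of $b_E$, trivial on $Y$, whose $i$th factor has minimal degree in $\bar b_i$ exactly when $L_i\in\Sigma$. If $\theta\in\mathrm{Irr}(b_K)$ lies over it, then $G_\theta$ stabilises $\Sigma$. So $v|H:H_\Sigma|\le e$.

Next we find $\theta\in\mathrm{Irr}(b_K)$ whose stabiliser is $K$-good for $\Psi_{\rm alt}$. Lemma 4.2 gives such a character $\phi$ of $b_C$. The set $\mathrm{Irr}(b_{CE}|\phi)$ is the product, over $i$, of the sets of characters of $b_i$ with a prescribed central character. So Lemma 4.1(b) gives such a character of $b_{CE}$.

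Continue through the derived series of $K/CE$. For an abelian factor $M/N$ and $\phi\in\mathrm{Irr}(b_N)$, the set $\mathrm{Irr}(b_M|\phi)$ is one orbit of the stabiliser of $b_M$ in $\mathrm{Irr}(M/N)$. It is therefore an affine space, and Lemma 4.1(a) applies to $G_\phi$. This produces $\theta$.

Now (4.1), Proposition 4.3 for $(G_\theta)^\dagger$, and (8.1) give $\Psi_{\rm alt}(H)\ll e$. By Lemma 5.1, there is $K\le M\trianglelefteq G$ with $v|G:M|\ll e$ whose orbits on the components have size at most $n_1^2$. The block $b_M$ dominates a block of $M/Y$ with defect group $(D\cap M)/Y$, and the heights in that block are at most $e$. Apply Proposition 7.2 to it.

**Step 2. $\beta(D/Y)\ll e$.**

Let $C^\infty$ be the perfect residual of $C$. Consider quadruples $(T,N,\theta,B_T)$ with the following properties:

* $C^\infty E\le T\le K$ and $E\le N\trianglelefteq T$, and $N/E$ is a $p'$-group;
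* $\theta\in\mathrm{Irr}(N)$ is $T$-invariant;
* $B_T$ is a block of $T$ with a defect group $D_T$ that is $K$-conjugate to $D\cap K$;
* $\mathrm{Irr}(B_T|\theta)$ contains a character of height zero and none of height greater than $e$.

One exists with $N=E$: apply the Clifford correspondence to a character of height zero in $b_K$. Choose one with $|T:N|$ minimal.

Let $N_1/N=O_{p'}(T/N)$. The group $C^\infty\cap N_1$ is subnormal in $G$, and is an extension of a subgroup of $Z(C)$ by a $p'$-group. So it is central in $C$. By the three subgroups lemma, $C^\infty$ centralises $N_1$. The Clifford correspondence over $N_1$, applied to the character of height zero, therefore gives another quadruple. By minimality, $N_1=N$.

A component of $T/N$ would lie in $C^\infty N/N$, because $T/C^\infty N$ is solvable. It would then lift to a component of $C^\infty$, and there are none. So $F^*(T/N)=O_p(T/N)$.

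Consequently the central extension $T^\dagger$ of $T/N$ attached to $\theta$ has just one block over the relevant central character, and its defect groups are Sylow subgroups. By Section 2, all of $\mathrm{Irr}(T|\theta)$ lies in $B_T$, the group $D_TN/N$ is Sylow in $T/N$, and $h(\tau\eta)=v(\eta(1))$.

Thus $e(T|\theta)\le e$. Some $\eta$ has $p'$-degree, so the cohomology class has $p'$-order. Theorem 6.1 gives
$$\beta\big((D\cap K)/(D\cap E)\big)\ll e.$$

The group $R/Y$ embeds in $R/C_R(E)\times(D\cap K)/(D\cap E)$, and the first factor is abelian. Since $v|D:R|\ll e$, we obtain $\beta(D/Y)\ll e$.

**Step 3. $\beta(D)\ll e$.**

By the list of Schur multipliers, $\mathrm{Aut}(L_i)$ induces on $O_p(L_i)$ a group with a normal Sylow $p$-subgroup, with one possible family of exceptions. In that family, $p=2$, the group $O_2(L_i)$ is noncyclic, and $L_i/Z(L_i)$ is one of
$$\mathrm{PSL}_3(4),\quad\mathrm{PSU}_6(2),\quad{}^2E_6(2),\quad\mathrm{P}\Omega_8^+(q).$$
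Call these components *exceptional*, and let $j$ be their number.

For exceptional $L_i$, the group $D\cap L_i$ is nonabelian. In characteristic 2 it is a Sylow subgroup [Hu]. Otherwise $L_i=\mathrm{Spin}_8^+(q)$ with $q$ odd. The semisimple label of $b_i$ has odd order, so its centraliser is a connected Levi subgroup. Then $D\cap L_i$ is a Sylow subgroup of the dual Levi subgroup, by [BDR] and [CE2, Theorem 21.14]. If it were abelian, this Levi subgroup would be a torus. All characters of $b_i$ would then have the same degree, which is not the case.

For each exceptional $L_i$, choose a nontrivial central element $z_i$ of $D\cap L_i$ in its derived subgroup. By averaging, some character of $Z(D\cap E)$ is nontrivial on at least $j/2$ of the $z_i$. An irreducible character of the central product $D\cap E$ lying over it has at least $j/2$ nonlinear factors. Lemma 2.2 for $b_E$ and Step 2 now give
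$$j/2\le\beta(D\cap E)\le e+\beta(D/Y)\ll e.$$

Let $K_1$ consist of the elements of $K$ that centralise $O_p(L_i)$ for each exceptional $L_i$ and induce a $p$-element on every other $O_p(L_i)$. Then $K_1\trianglelefteq G$ and $v|K:K_1|\ll j\ll e$.

The group $K_1/C_{K_1}(Y)$ is a $p$-group, and the covered block of $C_{K_1}(Y)$ is invariant. So $K_1=(D\cap K_1)C_{K_1}(Y)$. Lemma 2.2 for $b_{K_1}$ gives $\beta(D\cap K_1)\le e+\beta(D/Y)\ll e$. Therefore
$$\beta(D)\le v|D:D\cap K|+v|K:K_1|+\beta(D\cap K_1)\ll e.\qquad∎$$
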